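# Aspherical Lagrangian submanifolds, periods and sharp embeddings of stabilized polydiscs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$ and $N\ge1$. We prove that the product of $n-1$ discs of area $1$ with $\mathbb C^{N+1}$ embeds symplectically into $B^{2n}(R)\times\mathbb C^N$ if and only if $R\ge n+1$. The case $n=2$ is the theorem of Hind and Kerman. We also extend the Lagrangian squeezing theorem of Hind and Opshtein to long product tori of any dimension. The obstruction comes from the circle action on moduli spaces of discs bounded by an aspherical Lagrangian. An embedding with $R<n+1$ would produce a Laurent polynomial in $n-1$ variables with the periods of $\mathbb{CP}^n$, which the monodromy theorem forbids.

## 1 Introduction

### 1.1 Polydiscs in stabilized balls

Write $B^{2n}(R)=\{z\in\mathbb C^n:\pi|z|^2<R\}$, $D(a)=B^2(a)$, $D(\infty)=\mathbb C$, $S^1(a)=\partial D(a)$ and $P(a_1,\dots,a_n)=\prod_iD(a_i)$. Let $\mathbb{CP}^n(R)$ be the projective space whose lines have area $R$. It contains $B^{2n}(R)$.

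By Gromov's non-squeezing theorem [Gr], the smallest factor of a polydisc cannot be made smaller. Guth [Gu] discovered that the other factors behave differently: an arbitrarily large factor can be squeezed at a cost depending only on the smallest one. For a four-dimensional ball the cost is known exactly.

**Theorem 1** (Hind–Kerman [HK]; Pelayo–Vũ Ngọc [PV] for the endpoint). *For $N\ge1$, the product $D(1)\times\mathbb C^{N+1}$ embeds symplectically into $B^4(R)\times\mathbb C^N$ if and only if $R\ge3$.*

There is a Lagrangian counterpart. Hind and Opshtein [HO] proved that, for $x\ge2$, a Hamiltonian diffeomorphism can move $S^1(1)\times S^1(x)$ into $B^4(R)$ if and only if $R>3$.

Both obstructions rest on holomorphic curves in dimension four. For a ball of dimension $2n$, the corresponding problem is to decide when
$$P(1,\dots,1,\infty)\times\mathbb C^N\hookrightarrow B^{2n}(R)\times\mathbb C^N. \tag{1.1}$$
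Multiplying the embedding of Theorem 1 by $D(1)^{n-2}$ solves (1.1) for $R\ge n+1$. The Gutt–Hutchings capacities [GH] give the necessary condition $R\ge n$. So do the Lagrangian capacity bounds of Cieliebak–Mohnke [CM] and Faisal–Li [FL] for balls and ellipsoids. These bounds do not distinguish $P(1,\dots,1,\infty)$ from the cube $P(1,\dots,1)$, which does fit into $B^{2n}(n)$. To our knowledge, no better bound was known for any $n\ge3$. In this paper we close the gap between $n$ and $n+1$.

### 1.2 Discs on aspherical Lagrangians

Fukaya [F] and Irie [I] regard the moduli spaces of discs bounded by a Lagrangian $L$ as chains on its free loop space. Li [Li] made this construction $S^1$-equivariant. His argument shows that the constant loops of $L$ become a boundary once the equivariant differential is deformed by discs. For aspherical $L$, this forces Maslov index two discs whose boundaries have centralizers of finite index.

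We use the same mechanism in $\mathbb{CP}^n\times T^{2N}$, where it gives numerical information. The count of Maslov index two discs is a central element $W$ of $\mathbb Z[\pi_1L]$, and the circle action determines the constant terms of the powers of $W$. For monotone tori this last statement is Tonkonog's quantum periods theorem [T], proved by neck stretching.

A torus would not suffice for (1.1), because every stabilizing direction would add a variable to $W$. We take instead
$$L=T^{n-1}\times S^1\times(\text{a product of hyperbolic surfaces}),$$
with the middle circle very long. Centrality removes the surfaces from $W$, and area removes the long circle. Only $n-1$ variables are left, and the periods of $\mathbb{CP}^n$ need $n$.

### 1.3 New results

Let $n\ge2$ and $N\ge0$. Put $M=\mathbb{CP}^n(n+1)\times T^{2N}$, where $T^{2N}$ is a linear symplectic torus, and put $d=n+N$. Let $F$ be a product of closed oriented surfaces of genus two, possibly a point. Let $Q=S^1\times F$ and $T=\mathbb R^r/\mathbb Z^r$, with $r\ge1$ and $r+\dim Q=d$.

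Denote by $w:\pi_1(T\times Q)\to\mathbb Z$ the winding number along the circle factor of $Q$, by $\mu$ the Maslov index, and by $\operatorname{ct}$ the constant term of a Laurent polynomial.

**Theorem 2.** *Let $L\cong T\times Q$ be a Lagrangian submanifold of $M$ whose inclusion is null-homotopic. Suppose that there is a number $\delta>n+1+d/2$ with*
$$\omega(\beta)-\tfrac12\mu(\beta)=\delta\,w(\partial\beta)\qquad\text{for all }\beta\in\pi_2(M,L). \tag{1.2}$$
*Then there are a Laurent polynomial $W$ in $r$ variables and a sign $\varepsilon$ such that*
$$\operatorname{ct}\big(W^{(n+1)m}\big)=\varepsilon^m\,\frac{((n+1)m)!}{(m!)^{n+1}}\qquad\text{for all }m\ge0. \tag{1.3}$$

Our main application answers the question (1.1). It also applies when the last factor of the polydisc is large but finite.

**Theorem 3.** *Let $n\ge2$, $N\ge1$ and $6n+2N+10<x\le\infty$. The product of the $2n$-dimensional polydisc $P(1,\dots,1,x)$ with $\mathbb C^N$ embeds symplectically into $B^{2n}(R)\times\mathbb C^N$ if and only if $R\ge n+1$. The same holds with $\mathbb{CP}^n(R)$ in place of $B^{2n}(R)$.*

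Without stabilization we obtain the following.

**Theorem 4.** *Let $n\ge2$ and $(3n+4)/2<x<\infty$. A Hamiltonian diffeomorphism of $\mathbb C^n$ can move $S^1(1)^{n-1}\times S^1(x)$ into $B^{2n}(R)$ if and only if $R>n+1$. Moreover, $P(1,\dots,1,x)$ does not embed symplectically into $B^{2n}(R)$ when $R<n+1$.*

The embeddings in these theorems are products of known ones. What is new is that they are optimal.

The paper is organized as follows. Section 2 deduces Theorems 3 and 4 from Theorem 2. Section 3 introduces an elementary equivariant chain complex and reduces Theorem 2 to a chain level statement, Proposition 10. Section 4 proves that statement. Section 5 records what remains open.

Although $L$ is not monotone, the lower bound on $\delta$ makes virtual techniques unnecessary. We use the standard compactness, transversality and gluing theory of discs and spheres [MS, BC], and the orientations of [FOOO, Chapter 8].

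## 2 Proof of the embedding theorems

The first lemma is a quantitative form of a construction of Audin, Lalonde and Polterovich [ALP].

**Lemma 5.** *Let $N\ge2$ be even, let $\dim F=N$, and let $x>4b>0$. Then $Q=S^1\times F$ has a Lagrangian embedding into $D(x)\times\mathbb C^N$ with Liouville class $bw$ and Maslov class $2w$.*

*Proof.* The bundle $TF\otimes\mathbb C$ is trivial, and a trivialization can be corrected by a map to $U(1)$. By the Gromov–Lees theorem, $F$ therefore has an exact Lagrangian immersion into $\mathbb C^N$ with zero Maslov class. We may assume that its only multiple points are finitely many double points. Extend it to a symplectic immersion $\iota$ of a neighborhood of the zero section in $T^*F$.

Let $\varrho$ be the radius of $S^1(b)$. Choose $c>\varrho$ with $\pi(\varrho+c)^2<x$. Choose $f:F\to[-c,c]$ equal to $c$ near one preimage of each double point and to $-c$ near the other. For $\zeta=\zeta_1+i\zeta_2\in S^1(b)$ and $p\in F$, put
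$$(\zeta,p)\longmapsto\Big(\zeta+f(p),\ \lambda\,\iota\big(p,\lambda^{-2}\zeta_2\,df_p\big)\Big),\qquad\lambda\gg1.$$
The Liouville form pulls back to $\zeta_1d\zeta_2+d(f\zeta_2)$ plus an exact form. So this is a Lagrangian immersion with Liouville class $bw$. Shrinking $f$ to zero shows that its Maslov class is $2w$.

Suppose that $(\zeta,p)$ and $(\zeta',p')$ have the same image and that $\lambda$ is large. Then either $p=p'$, in which case $\zeta=\zeta'$, or $p$ and $p'$ are near the two preimages of a double point. The second case is impossible, since the circles $S^1(b)\pm c$ are disjoint. ∎

The second lemma uses monodromy to bound a number of variables. The same idea is applied to diagonals of rational functions in [HKM].

**Lemma 6.** *A Laurent polynomial $W$ in $r\ge1$ variables satisfying (1.3) has $r\ge n$.*

*Proof.* Put $G=\varepsilon W^{n+1}$. Then
$$\Phi(y):=\sum_{m\ge0}\operatorname{ct}(G^m)\,y^m={}_nF_{n-1}\Big(\tfrac1{n+1},\dots,\tfrac n{n+1};1,\dots,1;(n+1)^{n+1}y\Big).$$
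No upper parameter is an integer. Hence the monodromy representation of this hypergeometric equation is irreducible, and its local monodromy at $0$ is a single unipotent Jordan block of size $n$ [BH, §3]. In particular, the analytic continuations of $\Phi$ span the space of solutions.

Let $U_y=(\mathbb C^*)^r\setminus\{yG=1\}$. For small $y$,
$$\Phi(y)=\frac1{(2\pi i)^r}\int_{|z_1|=\dots=|z_r|=1}\frac{1}{1-yG}\,\frac{dz_1}{z_1}\cdots\frac{dz_r}{z_r}.$$
Over a Zariski open subset of the $y$-line, $U_y$ is the complement of a relative normal crossing divisor $Z_y$ in a smooth projective family $\overline U_y$. Integrating the above form over all $r$-cycles exhibits the hypergeometric local system as a subquotient of $H_r(U_y;\mathbb C)$.

By the monodromy theorem of Katz [K, §14], the Jordan blocks of a local monodromy on $H^r(U_y)$ have size at most the number of pairs $(p,q)$ with $p+q=r$ and $H^q(\overline U_y,\Omega^p(\log Z_y))\neq0$. Since $\overline U_y$ is rational, the pair $(0,r)$ does not occur. The blocks thus have size at most $r$, and $n\le r$. ∎

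*Proof of Theorem 3.* Existence for $R\ge n+1$ follows from Theorem 1 and the inclusion $D(1)^{n-2}\times B^4(3)\subset B^{2n}(n+1)$.

Suppose there is an embedding into $\mathbb{CP}^n(R)\times\mathbb C^N$ with $R<n+1$. Choose $b$ with $(3n+N+5)/2<b<x/4$. If $N$ is odd, multiply the embedding by $\mathbb C$ and replace $N$ by $N+1$. In either case $N$ is now even, and $\delta:=b-1$ exceeds $n+1+(n+N)/2$.

After rescaling by $\lambda=(n+1)/R>1$ we have an embedding
$$\psi:P(\lambda,\dots,\lambda,\lambda x)\times\mathbb C^N\hookrightarrow\mathbb{CP}^n(n+1)\times\mathbb C^N.$$
Let $L=\psi(S^1(1)^{n-1}\times Q)$, with $Q$ given by Lemma 5. It lies in the image of a compact convex set. This image embeds in $M$ when the torus $T^{2N}$ is large enough, and the inclusion of $L$ is then null-homotopic.

Every class in $\pi_2(M,L)$ is the sum of a disc in that image and a multiple of the line. The difference $\omega-\mu/2$ equals $\delta w$ on the former and vanishes on the latter. So (1.2) holds with $r=n-1$. This contradicts Theorem 2 and Lemma 6. ∎

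*Proof of Theorem 4.* For $R>n+1$, multiply the torus provided by [HO] in $B^4(R-n+2)$ by $S^1(1)^{n-2}$.

Conversely, a Hamiltonian image of the torus in $B^{2n}(n+1)$ satisfies the hypotheses of Theorem 2 with $N=0$, $Q=S^1$, $r=n-1$ and $\delta=x-1$. This contradicts Lemma 6. An embedding of the polydisc with $R<n+1$ gives, after rescaling, a torus satisfying the same hypotheses. ∎

## 3 Equivariant chains on the torus

### 3.1 A chain model

Let $C_i$ be the $\mathbb Q$-span of the affine $i$-simplices with rational vertices in $T$, regarded as currents. Thus degenerate simplices are zero, and a simplex equals any of its subdivisions. Addition in $T$ makes $C_*$ a graded commutative dg algebra with homology $\Lambda^*\mathbb Q^r$.

Integration of invariant forms defines an algebra map $\operatorname{av}:C_*\to\Lambda^*\mathbb Q^r$, which sends a cycle to its homology class. A cycle with zero average is the boundary of a chain with zero average, since a bounding chain can be corrected by a cycle.

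For $h\in\mathbb Z^r$, let $[h]\in C_1$ be the loop $s\mapsto sh$, $0\le s\le1$, so that $\operatorname{av}[h]=h$. The loops $[h+\gamma]$ and $[h]+[\gamma]$ differ in general, but
$$[h+\gamma][\gamma]=[h][\gamma]. \tag{3.1}$$

Fix a Laurent polynomial $W=\sum_\gamma n_\gamma z^\gamma$ with integer coefficients. Put $\mathcal K=\bigoplus_{h\in\mathbb Z^r}C_*z^h$ and define
$$\Delta(\sigma z^h)=[h]\sigma\,z^h,\qquad \kappa(\sigma z^h)=\sum_\gamma n_\gamma[\gamma]\sigma\,z^{h+\gamma},\qquad \mathfrak d=\partial-\kappa.$$
The operator $\Delta$ models rotation of loops, and $\kappa$ models the bracket with Maslov index two discs. The operators $\partial,\kappa,\Delta$ square to zero and anticommute; for the pair $\kappa,\Delta$ this is (3.1). Multiplication by $W$ commutes with $\partial$ and $\kappa$. Let $\nu$ be the operator that multiplies $2i$-dimensional chains by $i$.

Let $T_h$ be the quotient of $T$ by the image of $[h]$, so that $T_0=T$. Let $\mathcal D\subset\mathcal K$ be spanned by the elements $\sigma z^h$ for which $\sigma$ pushes forward to zero in $T_h$. For $h\ne0$, this condition is equivalent to $[h]\sigma=0$.

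**Lemma 7.** *We have $\mathfrak d\mathcal D\subset\mathcal D$, $\Delta\mathcal K\subset\mathcal D$, and $W\Delta x\equiv-\kappa x$ modulo $\mathcal D$ for all $x\in\mathcal K$.*

*Proof.* Clearly $\partial\mathcal D\subset\mathcal D$ and $\Delta\mathcal K\subset\mathcal D$. Let $\sigma z^h\in\mathcal D$. Then $[h]\sigma=0$, so $[h+\gamma][\gamma]\sigma=0$ by (3.1). If $h+\gamma\neq0$, this says that $[\gamma]\sigma z^{h+\gamma}\in\mathcal D$. If $h+\gamma=0$, then $[\gamma]\sigma=-[h]\sigma=0$. Hence $\kappa\mathcal D\subset\mathcal D$. The last assertion holds because $[h]$ and $-[\gamma]$ have the same image in $T_{h+\gamma}$. ∎

### 3.2 Lifting the powers of $W$

We write $x^{(i)}$ for the $i$-dimensional part of $x$, and $e\in C_0$ for the origin of $T$.

**Lemma 8.** *There are elements $x_k\in\mathcal K_{\mathrm{even}}$, $k\ge0$, with $x_k^{(0)}=eW^k/k!$, with $\operatorname{av}x_k^{(2i)}=0$ for $i>0$, and with*
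$$\mathfrak dx_k=-\Delta x_{k+1}.$$

*Proof.* We solve
$$\partial x_k^{(2i+2)}=\kappa x_k^{(2i)}-\Delta x_{k+1}^{(2i)}$$
by induction on $i$, for all $k$ at once. For $i=0$ the right side is a sum of loops. For $i>0$ its boundary is $(\kappa\Delta+\Delta\kappa)x_{k+1}^{(2i-2)}=0$. So it is always a cycle.

Its average vanishes for $i>0$ by induction. For $i=0$ it vanishes by the Leibniz rule for the derivation $z^h\mapsto hz^h$, applied to $W^{k+1}$. Hence it bounds a chain with zero average. The process stops because $C_i=0$ for $i>r$. ∎

**Lemma 9.** *The element $y=Wx_k-(k+1+\nu)x_{k+1}$ lies in $\mathfrak d\mathcal K+\mathcal D$.*

*Proof.* Modulo $\mathcal D$, Lemmas 7 and 8 give
$$\mathfrak d(Wx_k)=-W\Delta x_{k+1}\equiv\kappa x_{k+1},\qquad\mathfrak dx_{k+1}\equiv0.$$
For any even element $x$,
$$(\mathfrak d\nu x)^{(2i+1)}=(i+1)(\mathfrak dx)^{(2i+1)}+\kappa x^{(2i)}.$$
Thus $\mathfrak d\nu x_{k+1}\equiv\kappa x_{k+1}$, and so $\mathfrak dy\in\mathcal D$. Also $\operatorname{av}y=0$.

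We show more generally that $y\in\mathfrak d\mathcal K+\mathcal D$ whenever $y$ is even, $\mathfrak dy\in\mathcal D$, and each coefficient $y_h$ has a pushforward to $T_h$ with zero average. Discarding elements of $\mathcal D$, suppose that $y$ has no terms of dimension less than $2i$. The pushforward of $y_h^{(2i)}$ is then a cycle with zero average. It bounds a chain with zero average in $T_h$, which we lift to a chain $v_h$ in $T$. Then $\operatorname{av}v_h\in h\wedge\Lambda^*\mathbb Q^r$.

Put $v=\sum_hv_hz^h$. The $2i$-dimensional part of $y-\mathfrak dv$ lies in $\mathcal D$. The coefficient of $z^{h+\gamma}$ acquires a term whose average lies in $\gamma\wedge h\wedge\Lambda^*\mathbb Q^r$, and this space maps to zero in $T_{h+\gamma}$. So $y-\mathfrak dv$ satisfies the same hypotheses, and we conclude by induction on $i$. ∎

### 3.3 Chain level statement of Theorem 2

**Proposition 10.** *Under the hypotheses of Theorem 2, there are $W\in\mathbb Z[\mathbb Z^r]$, a sign $\varepsilon$, and linear maps*
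$$I_l:\mathcal K_{\mathrm{even}}\to\mathbb Q,\qquad S_l:\mathcal K_{\mathrm{odd}}\to\mathbb Q\qquad(0\le l\le n)$$
*with the following properties, where $I_{n+1}:=\varepsilon(n+1)^{n+1}I_0$.*

1. *$I_0(x)$ is the total mass of the coefficient of $z^0$ in $x^{(0)}$.*
2. *$I_l$ vanishes on the even elements of $\mathcal D$ and of $\mathfrak d\mathcal K$.*
3. *$S_l(\Delta x)=I_l\big((l-\nu)x\big)$.*
4. *$I_{l+1}(x)=I_l(Wx)-S_l(\mathfrak dx)$.*

*Proof that Proposition 10 implies Theorem 2.* By (4), Lemma 8 and (3),
$$I_{l+1}(x_k)=I_l\big(Wx_k+(l-\nu)x_{k+1}\big).$$
By Lemma 9 and (2), the right side equals $(k+l+1)\,I_l(x_{k+1})$. Put $c_k=I_0(x_k)=\operatorname{ct}(W^k)/k!$. Applying this relation for $l=n,n-1,\dots,0$ in turn gives
$$\varepsilon(n+1)^{n+1}c_k=(k+n+1)^{n+1}c_{k+n+1}.$$
Since $c_0=1$, we get $c_{(n+1)m}=\varepsilon^m/(m!)^{n+1}$, which is (1.3). ∎

The recursion just obtained is Givental's quantum differential equation for $\mathbb{CP}^n$ [Gi].

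## 4 Moduli spaces

Fix an orientation and a spin structure on $L$, and let $\mathbb D$ be the closed unit disc. For a disc $u$ write $j(u)=\mu(u)/2\in\mathbb Z$, and write $w(u)$ for the winding number of its boundary. Call $u$ *balanced* if $w(u)=0$. By (1.2), a balanced disc has area $j(u)$.

### 4.1 Holomorphic discs

Choose a generic compatible almost complex structure $J_0$. Simple $J_0$-discs are then regular. So are the spheres in the class of the line, and their evaluation map is transverse to $L$.

Let $J=(J_\rho)_{\rho\in[0,1]}$ be a family of compatible almost complex structures, equal to $J_0$ for $\rho\notin(\frac13,\frac23)$. A *$J$-disc* is a map $u:(\mathbb D,\partial\mathbb D)\to(M,L)$ that is $J_{|z|}$-holomorphic at each point $z$. We do not divide by reparametrizations. The circle acts on $J$-discs by $(R_su)(z)=u(e^{2\pi is}z)$. Constant discs are regular, and nonconstant ones have finite stabilizers.

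**Lemma 11.** *For generic $J$, the $J$-discs with stabilizer $\mathbb Z/m$ and index $j$ form a manifold of dimension $d+2j/m$. Those with trivial stabilizer are regular, and on them the map $u\mapsto u(1)$ is transverse to the boundary evaluation map of simple $J_0$-discs.*

*Proof.* We follow the treatment of autonomous Hamiltonians in [FHS]. Let $u$ have trivial stabilizer. Its angular derivative solves a linear Cauchy–Riemann equation and is not identically zero, so its zeros are isolated. Choose a closed annulus $A\subset\{\frac13<|z|<\frac23\}$, centered at $0$, that avoids them. Then $\hat u(z)=(|z|,u(z))$ is an immersion on $A$. The set of pairs $z\ne z'$ in $A$ with $\hat u(z)=\hat u(z')$ is therefore compact.

Suppose that every $z\in A$ occurs in such a pair. Cover the set of pairs by finitely many products of disjoint closed discs on which $\hat u$ is an embedding. Baire's theorem then gives an open set and a smooth map $\chi$ on it, without fixed points, such that $\hat u\circ\chi=\hat u$. The Cauchy–Riemann equation makes $\chi$ holomorphic. Since $|\chi(z)|=|z|$, it is a nontrivial rotation. By unique continuation this rotation fixes $u$, a contradiction.

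So $\hat u$ has a nonempty open set of injective points in the region where $J$ can be varied. The arguments of [MS, §§3.2, 3.4] now show that the universal moduli space is regular and that evaluation at $1$ is a submersion on it. Sard's theorem gives the claims for $m=1$.

A disc with stabilizer $\mathbb Z/m$ has the form $v(z^m)$. Here $v$ has index $j/m$ and trivial stabilizer, and is holomorphic for the family $J_{\rho^{1/m}}$. The same argument applies to that family. ∎

**Lemma 12.** *No $J_0$-disc or $J$-disc with $w>0$ has area at most $n+1$.*

*Proof.* A regular disc $v$ satisfies $d+2j(v)\ge0$. If also $w(v)>0$, then its area is at least $\delta-d/2>n+1$. A $J$-disc with $w>0$ covers such a disc, by the proof of Lemma 11. By Lazzarini's theorem [La], the homology class of a $J_0$-disc is a positive integral combination of classes of simple curves. If the disc has $w>0$, so does one of these curves. ∎

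Consider a Gromov limit of balanced discs with $j\le n+1$. Each component has $w\le0$ by Lemma 12, and these numbers sum to zero. So **every component is balanced**. Each nonconstant disc component has $j\ge1$, and each nonconstant sphere has Chern number at least $n+1$.

The same reasoning applied to Lazzarini's decomposition shows that balanced $J_0$-discs with $j=1$ are simple. With one boundary marked point, and modulo reparametrization, they form a closed oriented $d$-manifold.

Let $\widetilde L$ be the universal cover of $L$. For $\gamma\in\pi_1L$ and generic $\tilde p\in\widetilde L$, let $n_\gamma$ be the signed number of these discs whose boundary lifts to a path from $\tilde p$ to $\gamma\tilde p$. This is the degree of a proper map to $\widetilde L$, so it does not depend on $\tilde p$. We fix an overall sign in Section 4.3.

**Lemma 13.** *The numbers $n_\gamma$ vanish unless $\gamma\in\mathbb Z^r=\pi_1T$, and only finitely many are nonzero.*

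*Proof.* Finiteness follows from compactness. Moving $\tilde p$ by deck transformations shows that $n_\gamma$ is invariant under conjugation; compare [D, EK]. Every nontrivial element of $\pi_1F$ has infinitely many conjugates, so a class with $n_\gamma\ne0$ has trivial component in $\pi_1F$. It also has $w(\gamma)=0$. ∎

We define $W=\sum_\gamma n_\gamma z^\gamma$.

### 4.2 Constraints

**Interior constraints.** Let $E=\Lambda^d_{\mathbb C}TM$, which is isomorphic to the pullback of $\mathcal O(n+1)$. The orientation of $L$ gives a nowhere zero section $s_L$ of $E|_L$. The bundle $E^{\oplus(n+1)}$ has the nowhere zero section $(z_0^{n+1},\dots,z_n^{n+1})$.

Since $L\to M$ is null-homotopic, the restriction of this section to $L$ is homotopic through nowhere zero sections to one of the form $(s,0,\dots,0)$. That in turn is homotopic to $(s,s_L,\dots,s_L)$, and then to $(s_L,\dots,s_L)$. Extending the homotopy, we obtain sections $s_1,\dots,s_{n+1}$ of $E$ that equal $s_L$ on $L$ and have no common zero. Perturb them generically away from $L$, and put
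$$Y_l=s_l^{-1}(0),\qquad A_0=M,\qquad A_l=Y_1\cap\dots\cap Y_l.$$
Then $Y_l\cap L=\emptyset$ and $A_{n+1}=\emptyset$. Every disc $u$ has intersection number $j(u)$ with $Y_l$.

**Barycenters.** Give $Q$ a product of flat and hyperbolic metrics. A compactly supported probability measure on $\widetilde Q$ has a barycenter, the unique minimum of its mean squared distance. This minimum is nondegenerate, so the barycenter varies smoothly in smooth families.

Let $u$ be a disc whose boundary has class $g\in\mathbb Z^r$. Such a disc is balanced. Lift $\theta\mapsto u(e^{2\pi i\theta})$ to a path $(\lambda_T,\lambda_Q)$ in $\mathbb R^r\times\widetilde Q$. Then $\lambda_Q$ is periodic and $\lambda_T(\theta+1)=\lambda_T(\theta)+g$. Define
$$\varphi(u)=\Big(\int_0^1\lambda_T\,d\theta,\ \operatorname{bar}\big((\lambda_Q)_*d\theta\big)\Big)\in T\times Q=L.$$
This is independent of the lift. Writing the action of $T$ on $L$ additively, we have
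$$\varphi(R_su)=\varphi(u)+sg. \tag{4.1}$$

The map $\varphi$ extends continuously to Gromov limits. Suppose the limit has principal component $v$, with trees of bubbles at the boundary points $e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_k}$. Suitably normalized lifts stay bounded on $[0,1]$. Away from the $\theta_i$, they converge to a lift of $v|_{\partial\mathbb D}$ that jumps at $\theta_i$ by an element $\gamma_i\in\pi_1L$. By dominated convergence, $\varphi$ converges to the value of the same formula on this broken lift.

The limit depends only on the data $(v,\theta_i,\gamma_i)$, and for fixed $\gamma_i$ it depends on them smoothly. For a single bubble with class $\gamma\in\mathbb Z^r$ at $\theta\in[0,1]$, it is
$$\varphi(v)+(1-\theta)\gamma=\varphi(v)-\theta\gamma. \tag{4.2}$$

**The moduli spaces.** Fix a generic point $p_0\in L$. Let $\sigma$ be a rational $i$-simplex in $T$, let $h\in\mathbb Z^r$, and let $0\le l\le n$. Let $\mathcal M_l^j(\sigma z^h)$ be the space of pairs $(t,u)$, where $t\in\sigma$ and $u$ is a $J$-disc of index $j$ and boundary class $-h$, such that
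$$u(0)\in A_l,\qquad\varphi(u)+t=p_0.$$
Let $\mathcal S_l^j(\sigma z^h)$ be the space of triples $(\rho,t,u)$ satisfying in addition $\rho\in(0,1)$ and $u(\rho)\in Y_{l+1}$. The expected dimensions are
$$\dim\mathcal M_l^j=i+2j-2l,\qquad\dim\mathcal S_l^j=i+2j-2l-1.$$

The sections $s_l$ can be perturbed independently. By Sard's theorem, generic $s_l$ and $p_0$ therefore make these constraints transverse on any given countable collection of manifolds. We require this on the manifolds of Lemma 11, on the manifolds of data $(v,\theta_i,\gamma_i)$, on their fiber products with the spaces of index one discs, and on the spaces of lines meeting $L$. We do so for all rational simplices.

### 4.3 Compactness and ends

**Lemma 14.** *The spaces $\mathcal M_l^j$ and $\mathcal S_l^j$ of expected dimension $0$ are finite. Those of expected dimension $1$ are manifolds, whose boundary points and ends are of the following kinds.*

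- (a) *$t\in\partial\sigma$.*
- (b) *One disc of index one bubbles off at a boundary point, while $\rho$, if present, stays in $(0,1)$.*
- (c) *$\rho\to1$, and one disc of index one bubbles off at $1$, carrying the marked point $\rho$.*
- (d) *$\rho\to0$ without bubbling. This occurs only for $l<n$.*
- (e) *$\rho\to0$, the principal component is constant, and a line bubbles off at $0$, carrying both marked points. This occurs only for $l=n$ and $i=0$.*

*Proof.* In these dimensions $j\le n+1$, with equality only for $\mathcal S_n^{n+1}$ and $i=0$. So all components of a limit are balanced.

Suppose that a nonconstant sphere occurs. It absorbs all the area. Hence $j=n+1$, the sphere is in the class of the line, and every other component is constant. The sets $L$, $A_n$ and $Y_{n+1}$ are pairwise disjoint, so the node and the two marked points are distinct points of this sphere. This is case (e).

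Otherwise, forget the bubbles and record only $t$, $\rho$ and $(v,\theta_i,\gamma_i)$. The constraints still make sense for these data. We compare the dimension of the space of such data with the original dimension.

- A tree of total index $j'\ge1$ at a free boundary point lowers it by $2j'-1$.
- If $\rho\to1$, the marked point lies in a tree of index $j'\ge1$ attached at $1$, because $Y_{l+1}\cap L=\emptyset$. We forget $\rho$ and its constraint. The dimension drops by $2j'-1$.
- Each of the conditions $\rho=0$ and $t\in\partial\sigma$ lowers it by at least $1$.
- If $v$ is nonconstant with stabilizer $\mathbb Z/m$ and $m\ge2$, it drops by a further $2(m-1)j(v)/m\ge2$.

These losses add up, and spaces of negative dimension are empty. A tree of index one is a single disc. This leaves (a)–(d). The restriction in (d) holds because $A_{n+1}=\emptyset$. ∎

Only discs of index one are ever glued, so we need no regularity for the other bubbles. In (b) and (c), the node is a regular value of the evaluation map of index one discs. Indeed, the constraints are transverse both on the space of principal components and on its fiber product with these discs.

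Near each configuration (b), (c) or (e), standard gluing gives a collar of the unconstrained moduli space, and the constraints extend continuously to its boundary. We truncate the collar at a small value of the gluing parameter. By homotopy invariance of degree, the signed number of boundary points created in this way is the signed number of broken solutions.

**Orientations.** The spin structure orients the spaces $\mathcal N$ of parametrized discs, with the constant discs oriented as $L$. We orient $\mathcal M_l^j$ and $\mathcal S_l^j$ as preimages in $\sigma\times\mathcal N$ and $(0,1)\times\sigma\times\mathcal N$.

Near a configuration consisting of $v\in\mathcal N'$ and an index one bubble $b$, gluing identifies $\mathcal N$ with an open subset of $\operatorname{int}\mathbb D\times\mathcal N'$. The coordinate $\zeta\in\operatorname{int}\mathbb D$ is the position of a chosen interior point of the bubble, and $|\zeta|\to1$ at the broken configuration. By [FOOO, §8.3], this identification has a sign $\epsilon(b)$ which equals the local degree of the evaluation map at $b$, up to a factor depending only on $d$. We use the signs $\epsilon(b)$ to define $n_\gamma$.

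### 4.4 Proof of Proposition 10

Define $I_l(\sigma z^h)$ and $S_l(\sigma z^h)$ as the signed counts of the zero-dimensional spaces $\mathcal M_l^j$ and $\mathcal S_l^j$. The parity of $i$ determines which of the two is defined, and $j$ is then determined by $i$ and $l$. These counts are additive under subdivision. They vanish on degenerate simplices, where solutions could not be isolated. So they define linear maps on $\mathcal K$.

**Property (1).** For $l=0$ we have $j=-i/2$. Hence $i=j=0$, the disc is constant and $h=0$. For each point $t$ there is exactly one solution, the constant disc at $p_0-t$.

**Property (2).** Let $i$ be odd, and consider the one-dimensional space $\mathcal M_l^j(\sigma z^h)$. Its boundary points of kind (a) contribute $I_l(\partial\sigma\,z^h)$.

Consider the ends of kind (b), and fix the data $(t,v,\theta,\gamma)$. The signs $\epsilon(b)$ of the possible bubbles sum to $n_\gamma$. By Lemma 13, only classes $\gamma\in\mathbb Z^r$ contribute. For these, $v$ has boundary class $-(h+\gamma)$, and by (4.2) the constraint reads
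$$\varphi(v)+t-\theta\gamma=p_0.$$
The parameter $\theta$ carries the boundary orientation of $\partial\mathbb D$. So $v$ is counted against the chain $[-\gamma]\sigma=-[\gamma]\sigma$, and these ends contribute $-I_l(\kappa(\sigma z^h))$. The total is zero, which proves $I_l\circ\mathfrak d=0$.

For the statement about $\mathcal D$, we may assume $h\ne0$. Write $p_0=(t_0,q_0)$ and $\varphi=(\varphi_T,\varphi_Q)$. Consider the discs of index $j$, boundary class $-h$ and trivial stabilizer that satisfy $u(0)\in A_l$ and $\varphi_Q(u)=q_0$. They form a manifold $\mathcal P$ with a free circle action. The number $I_l(\sigma z^h)$ is the intersection number of $\sigma$ with the map $\tau=t_0-\varphi_T:\mathcal P\to T$.

By (4.1), $\tau(R_su)=\tau(u)+sh$. So this number is a fixed multiple of the intersection number of $\mathcal P/S^1\to T_h$ with the pushforward of $\sigma$. It therefore vanishes on $\mathcal D$.

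**Property (3).** Let $i$ be even. A solution counted by $S_l([h]\sigma\,z^h)$ is a tuple $(\rho,s,t,u)$ with $\varphi(u)+sh+t=p_0$. By (4.1), $u=R_su_0$, where $(t,u_0)$ is a solution counted by $I_l(\sigma z^h)$. The remaining condition is
$$u_0(\rho e^{2\pi is})\in Y_{l+1}.$$
The coordinates $(\rho,s)$ give $\mathbb D$ its complex orientation. Each $(t,u_0)$ is thus counted with the weight $u_0\cdot Y_{l+1}=j(u_0)=l-i/2$. This is (3).

**Property (4).** Let $i$ be even, put $x=\sigma z^h$, and consider the one-dimensional space $\mathcal S_l^j(x)$.

The boundary points and ends of kinds (a) and (b) are treated as in (2). Since the coordinate $\rho$ comes first, they contribute $-S_l(\mathfrak dx)$. For $l<n$, the ends of kind (d) contribute $-I_{l+1}(x)$.

At an end of kind (c), the marked point can be anywhere on the bubble $b$. For fixed $\rho$, its position on the bubble is an orientation preserving function of $\zeta$, given to first order by a positive multiple of $\rho-\zeta$. Each bubble is therefore counted with the weight $\epsilon(b)\,(b\cdot Y_{l+1})=\epsilon(b)$. Summing over the bubbles of class $\gamma$ gives $n_\gamma$, so again only $\gamma\in\mathbb Z^r$ contributes. By (4.2) with $\theta=0$, the constraint on the principal component is $\varphi(v)+t=p_0$. These ends contribute $I_l(Wx)$.

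Finally, let $l=n$. Ends of kind (e) occur only when $h=0$ and $\sigma$ is a point $t$. They correspond to lines whose points $0,1,\infty$ map to $A_n$, $Y_{n+1}$ and $p_0-t$. Let $H$ be the hyperplane class. Each $Y_l$ is dual to $(n+1)H$, so these lines are counted by the Gromov–Witten invariant
$$\big\langle(n+1)^nH^n,\ (n+1)H,\ \mathrm{pt}\big\rangle_{\mathrm{line}}=(n+1)^{n+1}.$$
One computes it with the product complex structure, which is regular in this class.

Gluing compares the complex orientation of the space of lines with that of the space of discs by a single sign, because the space of all maps $S^2\to M$ in this class is connected. So these ends contribute $-\varepsilon(n+1)^{n+1}I_0(x)=-I_{n+1}(x)$, for a sign $\varepsilon$ independent of $x$.

In every case the total is
$$I_l(Wx)-I_{l+1}(x)-S_l(\mathfrak dx)=0.$$
This proves Proposition 10, and with it Theorems 2, 3 and 4. ∎

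## 5 Miscellanies

**Fewer small factors.** For $1\le m\le n-1$, the domain $D(1)^m\times\mathbb C^{n-m+N}$ contains the domain of (1.1). By Theorem 3, it cannot embed into $B^{2n}(R)\times\mathbb C^N$ when $R<n+1$. We have shown that this bound is sharp only for $m=n-1$.

**Shorter polydiscs and tori.** The lower bounds on $x$ in Theorems 3 and 4 come from Lemmas 5 and 12, and we do not claim that they are optimal. The four-dimensional result of [HO] suggests the threshold $x\ge2$. In that range, discs of non-positive Maslov index can enter the compactifications, and the argument of Section 4 does not cover them.
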